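\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\G{\Gamma}
\newcommand\g{\gamma}
\newcommand\inv{^{-1}}
\newcommand\fk{\mathfrak k}
\newcommand\cH{\mathcal H}
\newcommand\cV{\mathcal V}
\newcommand\cR{\mathcal R}
\newcommand\ep{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Id}{Id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Local rigidity for automorphisms of free groups]{Local rigidity of
actions of automorphism groups of free groups on representation varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

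\begin{abstract}
Let $K$ be a compact connected Lie group and let $n\geq5$. We prove that the
action of $\Aut(F_n)$ on $\Hom(F_n,K)=K^n$ is locally rigid: every nearby
smooth action is smoothly conjugate to it. When $K$ is semisimple, the same
holds for every subgroup of finite index, and for the product of its action on
$K^n$ with any isometric action on a compact manifold.

The proof adapts an idea of Fisher and Margulis, who used property $(T)$ to
obtain regularity along a foliation on which a group acts isometrically. It
uses no hyperbolic dynamics and no superrigidity.
\end{abstract}

\maketitle

\section{\bf Introduction}

In all that follows, $K$ is a compact connected Lie group, $F_n$ is the free
group of rank $n\geq5$, and $\G=\Aut(F_n)$. Our main result is:

\begin{theorem}\label{thm:main}
The natural action of $\G$ on $X=\Hom(F_n,K)$ is $C^{\infty,\infty}$ locally
rigid. It is also $C^{k,k-5p}$ locally rigid for every integer $k\geq9p$, where
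$p=\lfloor\frac12\dim X\rfloor+2$.
\end{theorem}

\noindent{\bf Remark on regularity:} A smooth action need only be $C^{9p}$ close
to the natural one in order to be smoothly conjugate to it.

\medskip
Here the \emph{natural action} is $\g\cdot x=x\circ\g\inv$. A basis of $F_n$
identifies $X$ with the compact manifold $K^n$, and the action is then generated
by the maps which invert one coordinate or multiply one coordinate by another.
Local rigidity has its usual meaning.

\begin{defn}
Let $\rho$ be a smooth action of a finitely generated group on a closed manifold
$Z$, and let $l\leq k\leq\infty$. We call $\rho$ \emph{$C^{k,l}$ locally rigid}
if, for each neighborhood $\mathcal U$ of the identity in $\Diff^l(Z)$, every
$C^k$ action which is sufficiently $C^k$ close to $\rho$ on a finite generating
set is conjugate to $\rho$ by an element of $\mathcal U$.
\end{defn}

For semisimple $K$ we prove more.

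\begin{theorem}\label{thm:product}
Assume that $K$ is semisimple. Let $\G'<\G$ have finite index and let $\G'$ act
isometrically on a closed Riemannian manifold $M$, possibly a point. Then the
diagonal action of $\G'$ on $X\times M$ satisfies the conclusions of Theorem
\ref{thm:main}, with $p=\lfloor\frac12\dim(X\times M)\rfloor+2$.
\end{theorem}

The perturbations in these theorems are not assumed to preserve any structure.
Thus Theorem \ref{thm:main} has the following immediate consequence.

\begin{corollary}
Every smooth action of $\G$ on $K^n$ close enough to the natural one has a fixed
point, preserves a smooth measure, and commutes with a faithful smooth action of
the adjoint group of $K$. If $K$ is a torus, it factors through
$GL_n(\mathbb Z)$.
\end{corollary}

Zimmer \cite{Z} proposed the study of local rigidity for actions of higher rank
lattices, by analogy with Weil's theorem on lattices in Lie groups. Actions with
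enough hyperbolicity were treated by Hurder, Katok--Lewis, Katok--Spatzier and
Margulis--Qian \cite{Hu,KL,KS,MQ}, and isometric actions by Benveniste
\cite{Ben}. Fisher and Margulis \cite{FM} then proved local rigidity for all
quasi-affine actions of lattices in semisimple groups whose simple factors have
real rank at least two. A typical case is the action of a finite index subgroup
of $SL_n(\mathbb Z)$ on $\mathbb T^n\times M$, isometric on $M$. Theorem
\ref{thm:product} is the analogue of that case with $\mathbb Z^n$ replaced by
$F_n$.

Much less is known for groups other than lattices and abelian groups. Fisher's
survey \cite{F1} asks how large a group must be to have locally rigid actions,
and the actions on representation varieties are a basic test case. If $K$ is not
abelian, it contains a copy of $F_n$, so $\G$ acts faithfully on $X$. Since $\G$
is not linear \cite{FP}, the theory for lattices does not apply. Earlier work on
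these actions concerns the unperturbed dynamics. Goldman \cite{Go} proved
ergodicity for $K=SU(2)$, and Gelander \cite{Gel} for all $K$. Cantat, Dupont
and Martin-Baillon \cite{CDM} recently classified orbit closures and invariant
measures when $n$ is large in terms of $K$. To our knowledge, local rigidity was
not known for any nonabelian $K$ and any $n$. The closest earlier result that
applies to $\G$ is the following one, which became applicable when $\G$ was
shown to have property $(T)$ \cite{KNO,KKN}.

\begin{theorem}[Fisher and Margulis \cite{FM0}]
An isometric action of a discrete group with property $(T)$ on a closed
Riemannian manifold is $C^{\infty,\infty}$ locally rigid.
\end{theorem}

We borrow our main idea from \cite{FM0,FM}. There, property $(T)$ produces a
conjugacy which is regular along an invariant foliation on whose leaves the
group acts isometrically. Hyperbolic dynamics handles the other directions, and
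ellipticity combines the directions. Here we use the first mechanism in
\emph{every} direction. Each of the $n$ coordinate foliations of $K^n$ is
preserved, isometrically on leaves, by a large subgroup of $\G$, and together
these foliations span the tangent bundle. We also need a substitute for
superrigidity. We show that an infinitesimal deformation of the action is
essentially an infinitesimal deformation of the group law of $K$, which can be
removed by averaging. Finally, we pass from the linear problem to the nonlinear
one by a Newton iteration with almost cocycles, of the kind used by
Damjanovi\'c and Katok \cite{DK} for abelian actions. Related uses of the
Nash--Moser method appear in \cite{Ben,F2}.

Some lower bound on $n$ is necessary. For $n=2$ and $K$ a circle, the action
factors through $GL_2(\mathbb Z)$, an amalgam of two finite groups, and can be
deformed by conjugating one of them; compare \cite{Hu}. We do not decide the
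cases $n=3,4$, nor whether semisimplicity is needed in Theorem
\ref{thm:product}. The case $n=5$ of our results, and only that case, uses
Nitsche's preprint \cite{N} on property $(T)$ for $\Aut(F_4)$.

\section{\bf Nielsen moves, vector fields and cochains}\label{sec:setup}

This section sets up the linearized problem. Until subsection
\ref{sub:finiteindex} we work in the following setting.

\medskip
\noindent{\bf Standing assumptions:} The group $\G$ acts isometrically on a
closed Riemannian manifold $M$, not necessarily connected. Either $K$ is
semisimple or the action on $M$ is trivial. We write $\rho$ for the diagonal
action of $\G$ on $Z=X\times M$. We fix an $\Ad$-invariant inner product on the
Lie algebra $\fk$ of $K$, and give $Z$ the resulting product metric. Integrals
over $K$ and $X$ are taken with respect to Haar probability measure.

\subsection{Describing the group}

Fix a basis $a_1,\dots,a_n$ of $F_n$, and put $x_i=x(a_i)$ for $x\in X$.
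Products in $\G$ are compositions of maps. The group $\G$ is generated by the
set $S$ of Nielsen moves
$$R_{ij}:a_i\mapsto a_ia_j,\qquad L_{ij}:a_i\mapsto a_ja_i,\qquad
\iota_i:a_i\mapsto a_i\inv\qquad(i\neq j),$$
each of which fixes the remaining basis elements. They preserve Haar measure on
$X$. For distinct $i,j,k$ one checks on the basis that
\begin{equation}\label{eq:relations}
R_{jk}R_{ij}=R_{ij}R_{ik}R_{jk},\qquad R_{ij}\iota_jR_{ij}=\iota_j,\qquad
L_{ij}=\iota_iR_{ij}\inv\iota_i .
\end{equation}

We fix a finite presentation $\G=\langle S\mid\cR\rangle$ in which \emph{each
relator involves at most four indices}. Gersten's presentation \cite{Ge} of the
index two subgroup generated by the $R_{ij}$ and $L_{ij}$ has this property. To
obtain one for $\G$, add the relation $\iota_1^2=1$, the relations describing
conjugation by $\iota_1$, and an expression for each $\iota_1\iota_i$ as a word
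in the moves $R,L$ with indices $1,i$.

For $I\subset\{1,\dots,n\}$, let $S^I$ be the set of generators having no index
in $I$, and let $\G^I$ be the subgroup they generate. It fixes $a_i$ for
$i\in I$ and is the automorphism group of the free factor on the other basis
elements. We write $\G^i,\G^{ij}$ for $\G^{\{i\}},\G^{\{i,j\}}$, and so on.

\subsection{Vector fields}

Given an orthogonal representation $\tau$ of $\G$ on a real Hilbert space $U$,
we let $\G$ act orthogonally on $L^2(X;U)$ by
$$(\g f)(x)=\tau(\g)f(x\circ\g).$$
For example, $R_{ij}$ substitutes $x_ix_j$ for $x_i$ and then applies
$\tau(R_{ij})$. We denote by $E_I$ the operator that integrates out the
variables $x_j$ with $j\notin I$.

A tangent vector $\eta$ to $X$ at $x$, represented by a curve $x_t$, determines
for each $w\in F_n$ the element
$\eta_w=\frac{d}{dt}\big|_{t=0}x_t(w)x(w)\inv$ of $\fk$. These satisfy
$\eta_{ww'}=\eta_w+\Ad(x(w))\eta_{w'}$. In this way $T_xX$ is the space of
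crossed homomorphisms from $F_n$ to $\fk$.

Let $\cV$ be the space of $L^2$ vector fields on $Z$. The group $\G$ acts on it
by push-forward. These operators are bounded, but in general not orthogonal. Let
$U_0$ be the space of $L^2$ vector fields on $M$ and let $U_1=L^2(M;\fk)$. Both
are orthogonal representations of $\G$. The group $K$ acts on $U_1$ through
$\Ad$, commuting with $\G$, and we write this action as $y\mapsto gy$. Put
$$\cH=L^2(X;U_1),\qquad (\pi(w)f)(x)=x(w)f(x)\quad(w\in F_n,\ f\in\cH).$$
A vector field $u\in\cV$ has a component $u_0\in L^2(X;U_0)$ along $M$. Its
component along $X$ is a family $u_w\in\cH$, $w\in F_n$. We have
\begin{equation}\label{eq:fields}
u_{ww'}=u_w+\pi(w)u_{w'},\qquad (\g u)_{\g w}=\g(u_w),\qquad
(\g u)_0=\g(u_0).
\end{equation}
The components $u_j=u_{a_j}$ can be prescribed freely, and
$\|u\|^2=\sum_{j=0}^n\|u_j\|^2$.

\subsection{Cochains and their defect}\label{sub:cochains}

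The following definitions apply to any finitely presented group
$\langle S\mid\cR\rangle$ acting by bounded operators on a Hilbert space $V$. A
\emph{cochain} is a map $c:S\to V$, with norm $\|c\|^2=\sum_s\|c(s)\|^2$. It
extends uniquely to the free group on $S$ by the rule
$c(\g\g')=c(\g)+\g c(\g')$. Its \emph{defect} is
$$\ep(c)=\max_{r\in\cR}\|c(r)\|.$$
The cocycles are the cochains of defect zero. The coboundary of $u\in V$ is
$du(s)=su-u$, and $\ep(c+du)=\ep(c)$.

On the normal closure of $\cR$, the extension of $c$ is additive and satisfies
$c(\g r\g\inv)=\g c(r)$. Hence the values of $c$ on two words representing the
same group element differ by at most $C\ep(c)$, where $C$ depends on the two
words but not on $c$.

\section{\bf Property $(T)$ and spectral gaps}\label{sec:gap}

Here we collect the two estimates on orthogonal representations that we need.
They rest on the following known results.

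\begin{theorem}\label{thm:known}
\begin{enumerate}
\item The group $\Aut(F_q)$ has property $(T)$ for $q\geq4$.
\item For $q\geq3$ and any compact connected Lie group $K$, the action of
$\Aut(F_q)$ on $K^q$ is ergodic for Haar measure.
\end{enumerate}
\end{theorem}

\noindent Part (1) is proved in \cite{KNO} for $q=5$, in \cite{KKN} for
$q\geq6$, and in \cite{N} for $q=4$. We use it for $q=n-1$ and $q=n$. Part (2)
is proved in \cite{Gel}.

\subsection{Almost cocycles}

The next lemma is a linear form of the fixed point theorems of \cite{FM0}. It is
proved by the same ultraproduct argument.

\begin{lemma}\label{lem:T}
Let a finitely presented group with property $(T)$ act orthogonally on a Hilbert
space $V$. There is a constant $C$ such that for every cochain $c$ there is
$f\in V$ with $\|c-df\|\leq C\ep(c)$.
\end{lemma}

\begin{proof}
By Delorme's theorem \cite[Theorem 2.12.4]{BHV}, every cocycle in an orthogonal
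representation is a coboundary. This settles the case $\ep(c)=0$. If the lemma
fails, there are therefore cochains $c_j$ at distance $1$ from $dV$ with
$\ep(c_j)\to0$. After subtracting coboundaries we may assume $\|c_j\|\leq2$. The
sequence $(c_j)$ defines a cocycle in an ultrapower of $V$, which is the
coboundary of some $(f_j)$. Then $\|c_j-df_j\|\to0$ along the ultrafilter, a
contradiction.
\end{proof}

\subsection{A spectral gap in rank at least three}

\begin{proposition}\label{prop:gap}
There is a constant $C$ such that, for every $I$ with $|I|\leq n-3$, every
orthogonal representation $U$ of $\G$ and every $f\in L^2(X;U)$,
$$\|f-E_If\|\leq C\max_{s\in S^I}\|sf-f\|.$$
\end{proposition}

The main point is the scalar case.

\begin{lemma}\label{lem:gap}
For $q\geq3$ and any compact connected Lie group $K$, the representation of
$\Aut(F_q)$ on the space $L^2_0(K^q)$ of functions of mean zero has no almost
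invariant vectors.
\end{lemma}

\noindent{\bf Remark:} For $q\geq4$ this is immediate from Theorem
\ref{thm:known}, so the proof below is needed only when $n=5$. Deducing a gap
from the absence of invariant measures on covector directions is a known
strategy. See \cite{Bu} for tori and \cite{DD} for a microlocal argument of this
type.

\begin{proof}
Suppose that $f_j\in L^2_0(K^q)$ are almost invariant unit vectors. By
ergodicity they tend weakly to zero. After passing to a subsequence, they have a
microlocal defect measure \cite{Ger}. This is a probability measure $\omega$ on
the bundle of cotangent rays of $K^q$ such that
$\langle Af_j,f_j\rangle\to\int\sigma_A\,d\omega$ for every classical
pseudodifferential operator $A$ of order zero with principal symbol $\sigma_A$.
Conjugating $A$ by a diffeomorphism composes $\sigma_A$ with the cotangent lift.
Hence $\omega$ is invariant under $\Aut(F_q)$. We show that this is impossible.

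Write $K^q=K\times Y$, where $Y=\Hom(F',K)$ and
$F'=\langle a_2,\dots,a_q\rangle$. A covector at $(x_1,y)$ is a pair
$(\xi,\zeta)\in\fk\times T_y^*Y$. After renumbering the basis, we may assume
that the set of rays with $\xi\neq0$ has positive measure. On this set we
normalize $|\xi|=1$. For $w\in F'$, the map $(x_1,y)\mapsto(y(w)x_1,y)$ is given
by an element of $\Aut(F_q)$. Its derivative is
$(\theta,\eta)\mapsto(\eta_w+\Ad(y(w))\theta,\eta)$. So its cotangent lift sends
$(\xi,\zeta)$ to $(\xi',\zeta')$, where
\begin{equation}\label{eq:lift}
\xi'=\Ad(y(w))\xi,\qquad
\zeta'(\eta)=\zeta(\eta)-\langle\xi',\eta_w\rangle\quad(\eta\in T_yY).
\end{equation}
These maps preserve $y$ and $|\xi|$, and the formulas do not involve $x_1$.
Disintegrating over $Y$, we find a point $y$ and a probability measure
$\mathbb P$ on $\{|\xi|=1\}\times T_y^*Y$ which is invariant under
\eqref{eq:lift} for all $w\in F'$.

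Let $V\subset\fk$ be the span of the support of the law of $\xi$. It is nonzero
and invariant under $\Ad(y(F'))$. The crossed homomorphisms $F'\to V$ form a
space of dimension $(q-1)\dim V>\dim V$, so one of them, $\eta\in T_yY$, is not
a coboundary. Then $w\mapsto\eta_w$ is unbounded, because a group of Euclidean
isometries with a bounded orbit has a fixed point. Choose $w_j$ with
$|\eta_{w_j}|\to\infty$ and $\eta_{w_j}/|\eta_{w_j}|\to e\in V$. By invariance
and \eqref{eq:lift}, for all $w$ and all $t>0$,
$$\mathbb P\big(|\langle\xi,\eta_w\rangle|>2t\big)
=\mathbb P\big(|\zeta(\eta)-\zeta'(\eta)|>2t\big)
\leq2\,\mathbb P\big(|\zeta(\eta)|>t\big).$$
Taking $w=w_j$ and $t=|\eta_{w_j}|^{1/2}$ gives $\langle\xi,e\rangle=0$ almost
surely. So the unit vector $e\in V$ is orthogonal to $V$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
We use a standard tensor argument, as in \cite{Bek}. Put $q=n-|I|$ and
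$U'=L^2(K^I;U)$, so that $L^2(X;U)=L^2(K^q;U')$. Since $E_I$ commutes with
$\G^I$, we may assume $E_If=0$ and $\|f\|=1$. Regard $f$ as a Hilbert--Schmidt
operator $T:U'\to L^2_0(K^q)$, and put $A=(TT^*)^{1/2}$. The integral kernel of
$A$ is a unit vector in $L^2_0((K\times K)^q)$. The Powers--St\o rmer inequality
\cite{PS} says that $\|A'-A\|_{HS}^2\leq\|A'^2-A^2\|_{\rm tr}$ for positive
operators. Hence, for $s\in S^I$,
$$\|sAs\inv-A\|_{HS}^2\leq\|sTT^*s\inv-TT^*\|_{\rm tr}\leq2\|sf-f\|.$$
By Lemma \ref{lem:gap} for the group $K\times K$, the maximum of the left side
over $s\in S^I$ is at least a positive constant depending only on $K$ and $q$.
\end{proof}

\section{\bf Almost cocycles and the group law}\label{sec:L2}

In this section we prove the conclusion of Lemma \ref{lem:T} for the
non-orthogonal representation $\cV$.

\begin{theorem}\label{thm:L2}
There is a constant $C$ such that for every cochain $c:S\to\cV$ there is
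$u\in\cV$ with $\|c-du\|\leq C\ep(c)$.
\end{theorem}

The plan is as follows. In subsection \ref{sub:two} we arrange that $c(R_{ij})$
depends only on $x_i$ and $x_j$. Its main component is then a variation of the
product $x_ix_j$, and the first relation in \eqref{eq:relations} says that this
variation is associative to first order. In subsection \ref{sub:average} we
remove it by the classical averaging argument for $2$-cocycles on a compact
group. Subsection \ref{sub:rest} treats the remaining components.

\subsection{Reduction to functions of two variables}\label{sub:two}

The vector fields along $M$ form an invariant summand of $\cV$ on which $\G$
acts orthogonally, and Lemma \ref{lem:T} applies to it. So we may assume that
$c$ takes values in the vector fields along $X$. These split further, according
to the decomposition of $\fk$ into $[\fk,\fk]$ and the center. We treat the two
summands separately. Thus in this section $\cH=L^2(X;U)$, where $U$ is a summand
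of $U_1$, and by the standing assumptions one of the following holds:
\begin{enumerate}
\item[(a)] $\int_Kgy\,dg=0$ for all $y\in U$;
\item[(b)] both $K$ and $\G$ act trivially on $U$.
\end{enumerate}

All objects constructed below depend on $c$. We write $f\approx f'$ if
$\|f-f'\|\leq C\ep(c)$ for a constant $C$ independent of $c$. Functions are
compared in $L^2$, so such a relation may be integrated in any variable. Adding
a coboundary to $c$ does not change $\ep(c)$. Our goal is to reach
$c(s)\approx0$ for all $s\in S$ by adding coboundaries. A vector $y\in U$, or a
$U$-valued function $y$, is \emph{almost fixed} by $\g$ if
$\tau(\g)y\approx y$, with a constant that may depend on $\g$. The elements that
almost fix $y$ form a subgroup of $\G$.

Define $c(\g)$ for $\g\in\G$ by means of a fixed word representing $\g$, and put
$$b(\g,w)=c(\g)_{\g w}\in\cH .$$
By subsection \ref{sub:cochains} and \eqref{eq:fields}, for any given
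$\g,\g'\in\G$ and $w,w'\in F_n$,
\begin{equation}\label{eq:b}
\begin{aligned}
b(\g\g',w)&\approx b(\g,\g'w)+\g\, b(\g',w),\\
b(\g,ww')&=b(\g,w)+\pi(\g w)b(\g,w').
\end{aligned}
\end{equation}
Adding $du$ to $c$ adds $\g(u_w)-u_{\g w}$ to $b(\g,w)$. Since the $\g a_j$ form
a basis of $F_n$, we have $c(\g)\approx0$ as soon as $b(\g,a_j)\approx0$ for all
$j$.

Call $c$ \emph{reduced} if $b(s,a_j)\approx0$ for all $j$ and all $s\in S^j$.

\begin{lemma}\label{lem:reduced}
After adding a coboundary, $c$ is reduced.
\end{lemma}

\begin{proof}
The map $u\mapsto u_j$ is $\G^j$-equivariant. So $s\mapsto c(s)_j$, $s\in S^j$,
is a cochain of $\G^j\cong\Aut(F_{n-1})$ in the orthogonal representation $\cH$.
Its defect with respect to a finite presentation of $\G^j$ is at most $C\ep(c)$.
Lemma \ref{lem:T} gives $f_j\in\cH$ with $c(s)_j\approx sf_j-f_j$ for
$s\in S^j$. Subtract $du$, where $u_j=f_j$ for all $j$.
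\end{proof}

From now on $c$ is reduced. Define $\beta_{ij},\alpha_{ij}\in L^2(K^2;U)$ by
$$\beta_{ij}(x_i,x_j)=E_{ij}\,b(R_{ij},a_i),\qquad
\alpha_{ij}(x_i,x_j)=E_{ij}\,b(R_{ij},a_j),$$
and abbreviate $\tau_{ij}=\tau(R_{ij})$.

\begin{lemma}\label{lem:two}
We have $b(R_{ij},a_i)\approx\beta_{ij}(x_i,x_j)$ and
$b(R_{ij},a_j)\approx\alpha_{ij}(x_i,x_j)$. Both $\beta_{ij}$ and $\alpha_{ij}$
are almost fixed by $\G^{ij}$. For distinct $i,j,k$, the following hold as
relations between functions of $(g,h,t)\in K^3$:
\begin{align}
g\beta_{jk}(h,t)+\tau_{jk}\beta_{ij}(g,ht)
&\approx\beta_{ij}(g,h)+\tau_{ij}\beta_{ik}(gh,t),\label{eq:P1}\\
\beta_{jk}(h,t)+\tau_{jk}\alpha_{ij}(g,ht)
&\approx\alpha_{ij}(g,h)+h\tau_{ij}\alpha_{ik}(gh,t)\label{eq:P2}\\
&\qquad+\tau_{ij}\tau_{ik}\beta_{jk}(h,t),\notag\\
\alpha_{jk}(h,t)
&\approx\tau_{ij}\alpha_{ik}(gh,t)+\tau_{ij}\tau_{ik}\alpha_{jk}(h,t).
\label{eq:P3}
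\end{align}
\end{lemma}

\begin{proof}
Let $s\in S^{ij}$ and $w\in\{a_i,a_j\}$. Since $c$ is reduced, $b(s,w)\approx0$
and $b(s,R_{ij}w)\approx0$. Since $s$ commutes with $R_{ij}$ and fixes $w$,
\eqref{eq:b} gives
$$b(R_{ij},w)\approx b(R_{ij}s,w)=b(sR_{ij},w)\approx s\,b(R_{ij},w).$$
As $n-2\geq3$, Proposition \ref{prop:gap} gives the first assertion. Applying
$E_{ij}$ to the displayed relation gives the second.

By \eqref{eq:b} and the first relation in \eqref{eq:relations},
\begin{multline*}
b(R_{jk},R_{ij}w)+R_{jk}b(R_{ij},w)\\
\approx b(R_{ij},R_{ik}R_{jk}w)+R_{ij}b(R_{ik},R_{jk}w)
+R_{ij}R_{ik}b(R_{jk},w).
\end{multline*}
Take $w=a_i,a_j,a_k$ in turn and expand by the second formula in \eqref{eq:b}.
The terms $b(R_{jk},a_i)$, $b(R_{ik},a_j)$ and $b(R_{ij},a_k)$ are $\approx0$.
With $(g,h,t)=(x_i,x_j,x_k)$, what remains is \eqref{eq:P1}, \eqref{eq:P2} and
\eqref{eq:P3}.
\end{proof}

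We will add only one further kind of coboundary. Suppose that, for each $j$, the
function $\phi_j\in L^2(K;U)$ is almost fixed by $\G^j$. Put $u_j=\phi_j(x_j)$.
Then $c+du$ is again reduced, so Lemma \ref{lem:two} applies to it. We call the
passage from $c$ to $c+du$ \emph{correction by} $(\phi_j)$. It replaces
$\beta_{ij}(g,h)$ by
\begin{equation}\label{eq:correction}
\beta_{ij}(g,h)+\tau_{ij}\phi_i(gh)-\phi_i(g)-g\phi_j(h).
\end{equation}

\subsection{Averaging}\label{sub:average}

Put
$$A_{ij}(g)=\int\beta_{ij}(g,h)\,dh,\qquad \mu_{ij}=\int A_{ij}(g)\,dg,\qquad
\nu_{ij}=\int g\inv A_{ij}(g)\,dg.$$
These are almost fixed by $\G^{ij}$. Integrating \eqref{eq:P1} in $t$ gives, for
distinct $i,j,k$,
\begin{equation}\label{eq:P4}
\beta_{ij}(g,h)\approx gA_{jk}(h)+\tau_{jk}A_{ij}(g)-\tau_{ij}A_{ik}(gh).
\end{equation}
We would like to correct by $\phi_i=A_{ij}$, so we must make this function
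independent of $j$. The obstruction lies in the vectors $\mu_{ij}$ and
$\nu_{ij}$.

\begin{lemma}\label{lem:constants}
After a correction by constant functions, $\mu_{ij}\approx0$ and
$\nu_{ij}\approx\nu_{ik}$ for all distinct $i,j,k$.
\end{lemma}

\begin{proof}
In case (b) we have $\mu_{ij}=\nu_{ij}$, and integrating \eqref{eq:P4} gives
$\mu_{jk}\approx\mu_{ik}$. So there are $y_k\in U$ with $\mu_{ik}\approx y_k$
for all $i\neq k$. Correction by $(y_k)$ subtracts $y_j$ from $\beta_{ij}$, and
we are done.

Assume (a). Multiply \eqref{eq:P4} by $g\inv$, respectively by $(gh)\inv$, and
integrate in $g$ and $h$. In each case one term vanishes by (a), and we obtain
\begin{align}
\nu_{ij}&\approx\mu_{jk}+\tau_{jk}\nu_{ij},\label{eq:c1}\\
\iint(gh)\inv\beta_{ij}(g,h)\,dg\,dh&\approx\nu_{jk}-\tau_{ij}\nu_{ik}.
\label{eq:c2}
\end{align}
Fix $k\neq l$, and put $z_i=\nu_{ik}-\nu_{il}$ for $i\notin\{k,l\}$. The left
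side of \eqref{eq:c2} does not involve $k$. Hence $z_j\approx\tau_{ij}z_i$ for
distinct $i,j\notin\{k,l\}$. Also $z_i$ is almost fixed by $\G^{ikl}$, and $z_j$
by $\G^{jkl}$.

Since $n\geq5$, there is an index $r\notin\{i,j,k,l\}$. Then $R_{ir}$ almost
fixes $z_j$, so $z_i$ is almost fixed by $\theta=R_{ij}\inv R_{ir}R_{ij}$. This
automorphism sends $a_i$ to $a_ia_j\inv a_ra_j$ and fixes the other basis
elements. Choose an automorphism $\delta$ of $\langle a_j,a_r\rangle$ sending
$a_j\inv a_ra_j$ to $a_j$, and regard it as an element of $\G^{ikl}$. Then
$\delta\theta\delta\inv=R_{ij}$ almost fixes $z_i$, and so $z_j\approx z_i$. It
follows that $z_i$ is almost fixed by $\G^{jkl}$ for every $j\notin\{k,l\}$.
These groups generate $\G^{kl}$, because a generator has at most two indices and
$n-2\geq3$.

Thus, up to $\approx$, the vector $\nu_{ik}-\nu_{il}$ is a vector $z(k,l)$ which
is independent of $i$ and almost fixed by $\G^{kl}$. Clearly
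$z(l,k)\approx-z(k,l)$. Using a fourth index $i$, we get
$z(k,l)+z(l,r)\approx z(k,r)$ for distinct $k,l,r$. Put $y_1=0$ and
$y_k=z(k,1)$ for $k>1$. Then
$$\nu_{ik}-\nu_{il}\approx y_k-y_l,$$
and $y_k-y_l$ is almost fixed by $\G^{kl}$.

Define a cochain $e:S\to U$ by $e(s)=\tau(s)y_k-y_k$, where $k$ is chosen so
that $s\in S^k$. By the last paragraph, any two choices of $k$ give the same
value up to $\approx$. Each relator in $\cR$ omits some index $k$, and $e$
agrees up to $\approx$ with $dy_k$ on the letters of that relator. Hence
$\ep(e)\leq C\ep(c)$. By Lemma \ref{lem:T} for $\G$, there is $y\in U$ with
$e\approx dy$. Replace every $y_k$ by $y_k-y$. Now $y_k$ is almost fixed by
$\G^k$, so we may correct by $(y_k)$.

By \eqref{eq:correction} and (a), this correction subtracts $y_j$ from
$\nu_{ij}$. Afterwards $\nu_{ik}\approx\nu_{il}$ for all distinct $i,k,l$. Given
distinct $i,j,k$, choose a fourth index $l$. Then $\nu_{ij}\approx\nu_{il}$ is
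almost fixed by $R_{jk}\in\G^{il}$, and \eqref{eq:c1} gives $\mu_{jk}\approx0$.
\end{proof}

\begin{lemma}\label{lem:beta}
After a further correction, $\beta_{ij}\approx0$ for all $i\neq j$.
\end{lemma}

\begin{proof}
Since $\mu_{jk}\approx\mu_{ik}\approx0$, integrating \eqref{eq:P4} in $h$ gives
$A_{ij}\approx\tau_{jk}A_{ij}$. So
\begin{equation}\label{eq:P5}
\beta_{ij}(g,h)\approx A_{ij}(g)+gA_{jk}(h)-\tau_{ij}A_{ik}(gh).
\end{equation}
Multiplying by $g\inv$ and integrating in $g$, we find
$$A_{jk}(h)\approx\int g\inv\beta_{ij}(g,h)\,dg-\nu_{ij}+h\tau_{ij}\nu_{ik}.$$
By Lemma \ref{lem:constants}, the right side is independent of $k\notin\{i,j\}$
up to $\approx$. Since $i$ can be chosen to avoid any three indices, there are
functions $\phi_j$ with $A_{jk}\approx\phi_j$ for all $k\neq j$. The function
$\phi_j$ is almost fixed by every $\G^{jk}$, hence by $\G^j$. Correct by
$(\phi_j)$, and compare \eqref{eq:correction} with \eqref{eq:P5}.
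\end{proof}

\subsection{The remaining components}\label{sub:rest}

\begin{lemma}\label{lem:alpha}
If $c$ is reduced and all $\beta_{ij}\approx0$, then all $\alpha_{ij}\approx0$.
\end{lemma}

\begin{proof}
In case (b) this is immediate from \eqref{eq:P3}. Assume (a). Only one term of
\eqref{eq:P3} involves $g$. Comparing \eqref{eq:P3} with its integral in $g$, we
see that $\alpha_{ik}$ agrees, up to $\approx$, with its average in the first
variable. We denote this function of one variable by $\bar\alpha_{ik}$, and its
mean by $\kappa_{ik}$. Then $\kappa_{ik}$ is almost fixed by $\G^{ik}$.
Integrating \eqref{eq:P2} in $g$ and $t$ gives
\begin{equation}\label{eq:alpha}
\bar\alpha_{ij}(h)\approx\tau_{jk}\kappa_{ij}-h\tau_{ij}\kappa_{ik}.
\end{equation}
It therefore suffices to show that all $\kappa_{ij}\approx0$.

By \eqref{eq:alpha} and (a), we have
$\tau_{ij}\kappa_{ik}\approx-\int h\inv\bar\alpha_{ij}(h)\,dh$. The right side
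does not involve $k$, and $j$ can be chosen to avoid any three indices. So there
are vectors $\kappa_i$ with $\kappa_{ik}\approx\kappa_i$ for all $k\neq i$. As
before, $\kappa_i$ is almost fixed by $\G^i$. Integrating \eqref{eq:P3} now
gives $\kappa_j\approx\tau_{ij}(\kappa_i+\kappa_j)$, and hence
$$\|\kappa_i+\kappa_j\|\leq\|\kappa_j\|+C\ep(c)\qquad(i\neq j).$$
Put $\Sigma=(\sum_i\|\kappa_i\|^2)^{1/2}$. Summing over ordered pairs, we have
$$\sum_{i\neq j}\|\kappa_i+\kappa_j\|^2
=2(n-2)\Sigma^2+2\Big\|\sum_i\kappa_i\Big\|^2,\qquad
\sum_{i\neq j}\|\kappa_j\|^2=(n-1)\Sigma^2.$$
Minkowski's inequality gives
$\sqrt{2(n-2)}\,\Sigma\leq\sqrt{n-1}\,\Sigma+C\ep(c)$. Since $n>3$, all
$\kappa_i\approx0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
By Lemmas \ref{lem:reduced}--\ref{lem:alpha}, after adding a coboundary, $c$ is
reduced and $c(R_{ij})\approx0$ for all $i\neq j$. Put $v=c(\iota_j)$. Since $c$
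is reduced, $v_i\approx0$ for $i\neq j$. The second relation in
\eqref{eq:relations} gives $v\approx R_{ij}v$. By \eqref{eq:fields},
$$\pi(a_i)v_j\approx v_{a_ia_j}\approx(R_{ij}v)_{a_ia_j}=R_{ij}(v_i)\approx0.$$
So $c(\iota_j)\approx0$ for all $j$. The third relation in \eqref{eq:relations}
then gives $c(L_{ij})\approx0$.
\end{proof}

\section{\bf Regularity along isometric foliations}\label{sec:foliations}

For $1\leq i\leq n$, consider the foliation of $Z$ by the copies of $K$ along
which only $x_i$ varies. The elements of $\G^i$ and the moves $L_{ik}$ map
leaves isometrically to leaves. In this section we show that they suffice to
recover the part of $u$ having high frequency along the leaves from $du$, by an
operator that commutes with the leafwise Laplacian.

Let $\Delta_i\geq0$ be the Laplacian of the bi-invariant metric on $K$ in the
variable $x_i$. It acts on $\cH$ and on $L^2(X;U_0)$, and componentwise on $\cV$
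and on cochains. Fix $\Lambda\geq0$ such that the matrix coefficients of $\Ad$
lie in the sum of the eigenspaces of the Laplacian of $K$ with eigenvalue at
most $\Lambda$. Let $P_i$ be the spectral projection of $\Delta_i$ for
$(\Lambda,\infty)$.

Fix $i$. For $0\leq j\leq n$ put $I_j=\{i,j\}\setminus\{0\}$. For $u\in\cV$, let
$D_iu$ be the finite list consisting of the functions
\begin{align}
&su_j-u_j&&(0\leq j\leq n,\ s\in S^{I_j}),\label{eq:D1}\\
&L_{ik}u_j-u_j&&(0\leq j\leq n,\ j\neq i,\ k\notin I_j),\label{eq:D2}\\
&L_{ik}u_i-u_k-\pi(a_k)u_i&&(k\neq i),\label{eq:D3}
\end{align}
where $1\leq k\leq n$. By \eqref{eq:fields}, each entry has the form $du(s)_0$
or $du(s)_{sa_j}$. So
$$D_i=B_i\circ d,$$
where $B_i$ extracts the corresponding entries $c(s)_0$ and $c(s)_{sa_j}$ from a
cochain $c$. The operator $B_i$ acts pointwise on $Z$, with smooth coefficients.

\begin{proposition}\label{prop:leaf}
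The operator $D_i$ commutes with the spectral projections of $\Delta_i$. There
is a constant $C$ such that $\|u\|\leq C\|D_iu\|$ whenever $P_iu=u$.
\end{proposition}

\begin{proof}
The operators $s\in S^i$ and $\pi(a_k)$, $k\neq i$, do not involve the variable
$x_i$. The operator $L_{ik}$ is the composition of $\tau(L_{ik})$ with the
substitution of $x_kx_i$ for $x_i$, which is an isometry of each leaf. This
proves the first assertion.

Let $P_iu=u$, and write $f\sim f'$ if $\|f-f'\|\leq C\|D_iu\|$ with $C$
independent of $u$. Put $\psi_j=E_{I_j}u_j$. Then $P_i\psi_j=\psi_j$, and
$u_j\sim\psi_j$ by \eqref{eq:D1} and Proposition \ref{prop:gap}. Choose
$k\notin I_j$. The function $\psi_j$ does not depend on $x_k$, and
$L_{ik}\psi_j$ depends on $x_i$ and $x_k$ only through $x_kx_i$. Since the
metric is bi-invariant,
$$P_kL_{ik}\psi_j=L_{ik}P_i\psi_j=L_{ik}\psi_j .$$
On the other hand $P_k\psi_j=0$. By the choice of $\Lambda$, also
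$P_k\pi(a_k)\psi_i=0$.

If $j\neq i$, then $L_{ik}\psi_j\sim\psi_j$ by \eqref{eq:D2}. Applying $P_k$
gives $L_{ik}\psi_j\sim0$, and hence $u_j\sim0$. Given this, \eqref{eq:D3} shows
that $L_{ik}\psi_i\sim\pi(a_k)\psi_i$. Applying $P_k$ again gives $u_i\sim0$.
\end{proof}

\section{\bf Final arguments}

\subsection{Ellipticity and tame estimates}

We now combine the estimates along the different foliations. As in the last
section of \cite{FM}, the point is that the sum of the leafwise operators is
elliptic.

Let $\Delta_0$ be the Laplacian of $M$ on $U_1$ and the connection Laplacian on
$U_0$. It acts on $\cV$ and commutes with $\G$. The operators
$\Delta_0,\dots,\Delta_n$ commute, and their sum $\Delta$ is an elliptic
operator on the vector fields of $Z$. We use the Sobolev norms
$\|u\|_k=\|(1+\Delta)^{k/2}u\|$, for vector fields and for cochains.

\begin{theorem}\label{thm:tame}
There are constants $C$ and $C_k$ with the following property. For every cochain
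$c:S\to\cV$ there is a vector field $u\in\cV$ such that
$$\|c-du\|_0\leq C\ep(c)\qquad\text{and}\qquad\|u\|_k\leq C_k\|c\|_k$$
for all integers $k\geq0$ for which $\|c\|_k<\infty$. In particular,
$H^1(\G,\Vect^\infty(Z))=0$.
\end{theorem}

\begin{proof}
A bounded operator $T$ between Hilbert spaces with closed range has a bounded
pseudo-inverse $T^+$. By definition, $T^+y$ is the vector $z\perp\ker T$ that
minimizes $\|y-Tz\|$. If $T$ respects orthogonal decompositions of its source
and target, then so does $T^+$.

By Theorem \ref{thm:L2}, the range of $d$ is the space of cocycles, which is
closed. Put $G_0=d^+$ and $u'=G_0c$. The same theorem gives
$\|c-du'\|_0\leq C\ep(c)$. For $1\leq i\leq n$, Proposition \ref{prop:leaf}
shows that $D_iP_i$ has closed range and that its kernel is $\ker P_i$. Put
$G_i=(D_iP_i)^+$. For each $0\leq i\leq n$, the operator $G_i$ commutes with the
spectral projections of $\Delta_i$. For $i\geq1$ it follows that $G_iD_i=P_i$.

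Decompose $\cV$ into joint eigenspaces of $\Delta_0,\dots,\Delta_n$, with
eigenvalues $\lambda_0,\dots,\lambda_n$. Let $Q_0$ be the projection onto the
sum of those with $\lambda_j\leq\max(\Lambda,\lambda_0)$ for all $j$. For
$i\geq1$, let $Q_i$ be the projection onto the sum of the remaining ones for
which $i$ is the first index with $\lambda_i=\max_j\lambda_j$. Then
$\sum_{i=0}^nQ_i=1$, and $Q_iP_i=Q_i$ for $i\geq1$. On the range of each $Q_i$
we have $1+\Delta\leq C(1+\Delta_i)$. Define
$$u=Q_0G_0c+\sum_{i=1}^nQ_iG_iB_ic .$$
Since $Q_iu'=Q_iG_iB_i\,du'$ for $i\geq1$, we have
$$u-u'=\sum_{i=1}^nQ_iG_iB_i(c-du').$$
So $\|u-u'\|_0\leq C\ep(c)$, and the first estimate follows because $d$ is
bounded. For the second, let $B_0$ be the identity. Then for $0\leq i\leq n$,
\begin{align*}
\|Q_iG_iB_ic\|_k&\leq C_k\|(1+\Delta_i)^{k/2}G_iB_ic\|\\
&\leq C_k\|G_i\|\,\|(1+\Delta_i)^{k/2}B_ic\|\leq C_k'\|c\|_k .\qedhere
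\end{align*}
\end{proof}

\subsection{Improving a perturbation}

Put $m=\lfloor\frac12\dim Z\rfloor+1$ and $p=m+1$. We write $|\cdot|_l$ for the
$C^l$ norm. We will use the Sobolev and interpolation inequalities
\begin{gather*}
\|u\|_l\leq C_l|u|_l,\qquad |u|_l\leq C_l\|u\|_{l+m},\\
\|u\|_t\leq\|u\|_0^{1-t/k}\|u\|_k^{t/k}\qquad(0\leq t\leq k).
\end{gather*}
For a vector field $u$, put $\Phi_u(z)=\exp_z u(z)$. An action $\rho'$ close to
$\rho$ determines a small cochain $c$ by
$$\rho'(s)=\Phi_{c(s)}\circ\rho(s)\qquad(s\in S).$$
We call $c$ the cochain of $\rho'$.

\begin{lemma}\label{lem:compose}
Fix $\g_1,\dots,\g_r\in\G$ and signs $e_1,\dots,e_r$. There is $\delta>0$ such
that, for $l\geq1$ and $C^l$ vector fields $u^1,\dots,u^r$ with
$|u^i|_1\leq\delta$, the composition of the maps
$\rho(\g_i)\Phi_{u^i}^{e_i}\rho(\g_i)\inv$ equals $\Phi_y$ for a vector field
$y$ satisfying
$$\Big|y-\sum_ie_i\g_iu^i\Big|_0\leq C\max_i|u^i|_1^2,\qquad
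|y|_l\leq C_l\big(1+\max_i|u^i|_l\big).$$
\end{lemma}

\begin{proof}
The first estimate is Taylor's formula in charts. The second follows from the
standard inequalities
$$|f\circ g|_l\leq C_l(1+|f|_l+|g|_l),\qquad |f\inv|_l\leq C_l(1+|f|_l).$$
These hold as long as $f$ and $g$, respectively $f$ and $f\inv$, remain in a
$C^1$ bounded set; see \cite[Part II, \S2]{Ha}. They also apply to the passage
between $u$ and $\Phi_u$, which in both directions is composition with a fixed
smooth map.
\end{proof}

\begin{lemma}\label{lem:step}
There is $\delta>0$ with the following property. Let $\rho'$ be a $C^k$ action,
$p\leq k\leq\infty$, whose cochain satisfies $\|c\|_p\leq\delta$, and let
$N\geq1$. Then there is a smooth vector field $v$ such that $\Phi_v$ is a
diffeomorphism and the cochain $c'$ of $\Phi_v\rho'\Phi_v\inv$ satisfies, for
all integers $1\leq l\leq k$,
\begin{align}
\|v\|_l&\leq C_l\|c\|_l,\label{eq:s1}\\
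\|c'\|_0&\leq C\|c\|_p^2+C_lN^{-l}|c|_l,\label{eq:s2}\\
1+|c'|_l&\leq C_lN^m(1+|c|_l).\label{eq:s3}
\end{align}
The constants do not depend on $\rho'$ or $N$.
\end{lemma}

\begin{proof}
We have $|c|_1\leq C\|c\|_p$. Let $r\in\cR$, and expand
$\rho'(r)\rho(r)\inv=\Id$ letter by letter. This gives a composition as in Lemma
\ref{lem:compose} whose linear term is $c(r)$. Hence $\ep(c)\leq C\|c\|_p^2$.

Take $u$ from Theorem \ref{thm:tame}, and let $v$ be its image under the
spectral projection of $1+\Delta$ for $[1,N^2]$. Then $v$ is smooth,
\eqref{eq:s1} holds, and $|v|_1\leq C\|c\|_p$. Moreover
$$\|u-v\|_0\leq N^{-l}\|u\|_l\leq C_lN^{-l}|c|_l,\qquad
|v|_l\leq C_l\|v\|_{l+m}\leq C_l'N^m|c|_l .$$
Apply Lemma \ref{lem:compose} to
$$\Phi_{c'(s)}=\Phi_v\circ\Phi_{c(s)}\circ\big(\rho(s)\Phi_v\inv\rho(s)\inv\big).$$
This gives \eqref{eq:s3}, and also $\|c'-(c-dv)\|_0\leq C\|c\|_p^2$. Since
$\|c-dv\|_0\leq C\ep(c)+C\|u-v\|_0$, we obtain \eqref{eq:s2}.
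\end{proof}

\subsection{Iteration and smoothness of the conjugacy}

The next theorem contains Theorem \ref{thm:main}, which is the case where $M$ is
a point.

\begin{theorem}\label{thm:general}
Under the standing assumptions of section \ref{sec:setup}, the action $\rho$ is
$C^{k,k-5p}$ locally rigid for every integer $k\geq9p$, and is
$C^{\infty,\infty}$ locally rigid.
\end{theorem}

\begin{proof}
Fix $k\geq9p$. Let $N_0\geq2$ be large, and put $N_{j+1}=N_j^{3/2}$. The
constants below do not depend on $j$ or $N_0$. Let $\rho_0$ be a $C^k$ action so
close to $\rho$ that its cochain satisfies $|c_0|_k\leq1$ and
$\|c_0\|_0\leq N_0^{-k/2}$. We construct actions
$\rho_{j+1}=\Phi_{v_j}\rho_j\Phi_{v_j}\inv$ by applying Lemma \ref{lem:step} to
$\rho_j$ with $N=N_j$. We claim that their cochains satisfy
\begin{equation}\label{eq:induction}
\|c_j\|_0\leq N_j^{-k/2},\qquad 1+|c_j|_k\leq N_j^{2p}.
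\end{equation}
This holds for $j=0$. If it holds for $j$, then interpolation gives
\begin{equation}\label{eq:interp}
\|c_j\|_t\leq CN_j^{-(k-t)/2+2pt/k}\qquad(0\leq t\leq k).
\end{equation}
In particular $\|c_j\|_p\leq CN_j^{-k/2+p}\leq\delta$ if $N_0$ is large, so the
lemma applies. By \eqref{eq:s2} and \eqref{eq:s3} with $l=k$,
$$\|c_{j+1}\|_0\leq CN_j^{-k+2p},\qquad 1+|c_{j+1}|_k\leq CN_j^{3p-1}.$$
Since $k>8p$, these are at most $N_j^{-3k/4}$ and $N_j^{3p}$ when $N_0$ is
large. This proves \eqref{eq:induction} for $j+1$.

Put $l=k-5p$. By \eqref{eq:s1} and \eqref{eq:interp} with $t=l+m=k-4p-1$, we
have $|v_j|_l\leq CN_j^{-1/2}$. So $\sum_j|v_j|_l\leq CN_0^{-1/2}$.

Let $\Psi_0=\Id$ and $\Psi_{j+1}=\Phi_{v_j}\circ\Psi_j$, and embed $Z$ in a
Euclidean space. Then $\Psi_{j+1}-\Psi_j=(\Phi_{v_j}-\Id)\circ\Psi_j$. If
$1\leq t\leq l$ and the $\Psi_j$ are bounded in $C^{t-1}$, the chain rule gives
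\begin{equation}\label{eq:chain}
|\Psi_{j+1}-\Psi_j|_t\leq C|v_j|_l\,(1+|\Psi_j|_t).
\end{equation}
Since $\prod_j(1+C|v_j|_l)<\infty$, the $\Psi_j$ are then bounded in $C^t$. By
induction they are bounded in $C^l$. By \eqref{eq:chain} they converge in $C^l$
to a map $\Psi$ with
\begin{equation}\label{eq:small}
|\Psi-\Id|_l\leq C\sum_j|v_j|_l .
\end{equation}
For large $N_0$, the map $\Psi$ is therefore a $C^l$ diffeomorphism, as close to
the identity as we wish. We have $\Psi_j\rho_0(s)=\rho_j(s)\Psi_j$, and
$\rho_j(s)\to\rho(s)$ uniformly. So $\Psi$ conjugates $\rho_0$ to $\rho$. This
proves the first assertion.

Now let $\rho_0$ be smooth, and run the same construction with $k=9p$. We show
that the same map $\Psi$ is smooth. Let $l\geq1$ be arbitrary and put $t=l+m$.
We have $N_0N_1\cdots N_{j-1}\leq N_j^2$, and $N_j\geq2^{(3/2)^j}$ grows faster
than any exponential. Iterating \eqref{eq:s3} therefore gives
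$$1+|c_j|_{2t}\leq(C_{2t})^jN_j^{2m}(1+|c_0|_{2t})
\leq C_t'N_j^{2p}(1+|c_0|_{2t}).$$
By \eqref{eq:s1}, interpolation and \eqref{eq:induction},
$$|v_j|_l\leq C_l\|c_j\|_0^{1/2}\|c_j\|_{2t}^{1/2}
\leq C_l'(1+|c_0|_{2t})^{1/2}N_j^{-5p/4}.$$
So $\sum_j|v_j|_l<\infty$ for every $l$. The argument of the preceding paragraph
shows that $\Psi_j\to\Psi$ in $C^\infty$. If in addition $|c_0|_{2t}\leq1$, then
\eqref{eq:small} gives $|\Psi-\Id|_l\leq C_lN_0^{-1}$. As $\rho_0$ tends to
$\rho$ in the $C^\infty$ topology, we may let $N_0$ tend to infinity. Hence
$\Psi$ tends to the identity in the $C^\infty$ topology.
\end{proof}

\subsection{Subgroups of finite index}\label{sub:finiteindex}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Choose representatives $\g_1=1,\g_2,\dots,\g_r$ for $\G/\G'$. An action $\sigma$
of $\G'$ on a manifold $Y$ induces an action of $\G$ on
$\widehat Y=\{1,\dots,r\}\times Y$ by
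$$\g\cdot(i,y)=\big(j,\sigma(\g_j\inv\g\g_i)y\big),\qquad
\text{where }\g\g_i\in\g_j\G'.$$
The induced action depends continuously on $\sigma$ in each $C^k$ topology. The
action on $\widehat M$ is isometric. The diffeomorphism
$(i,x,y)\mapsto(\g_i\cdot x,(i,y))$ identifies the action induced from
$X\times M$ with the diagonal action of $\G$ on $X\times\widehat M$. Since $K$
is semisimple, Theorem \ref{thm:general} applies to this action.

A small perturbation of the action of $\G'$ on $X\times M$ thus induces an
action of $\G$ which is conjugate to the unperturbed induced action by a
diffeomorphism close to the identity. Such a diffeomorphism preserves the open
and closed set $\{1\}\times X\times M$. Its restriction to that set is the
required conjugacy for $\G'$.
\end{proof}

\end{document}
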